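# p-adic regulators of Fermat curves and the infinite order of their Ceresa cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Ceresa cycle of the Fermat curve of every degree N ≥ 4 has infinite order modulo algebraic equivalence. The same holds for all but finitely many non-hyperelliptic abelian covers of **P**¹ branched at three points. The proof computes a p-adic regulator modulo p as a terminating hypergeometric sum. We also prove Nemoto's vanishing conjecture for p-adic hypergeometric functions of logarithmic type, and Asakura's non-vanishing conjecture for a set of parameters of density one.

## 1. Introduction

Asakura [As] expressed p-adic regulators on K₂ of Fermat curves as values at t = 1 of p-adic hypergeometric functions, and conjectured that these values are nonzero. Nemoto [N1] generalized the functions and conjectured a family of zeros. The underlying problem is to decide when a p-adic regulator on a Fermat motive vanishes. We study this problem mainly for the Ceresa cycle, where it settles a question going back to Harris and Bloch.

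Let C be a smooth projective complex curve of genus g ≥ 3, with base point o and Jacobian J. Let $W_k\subset J$ be the image of $\mathrm{Sym}^kC$. The *Ceresa cycles* are $W_k-(-1)_*W_k$ for $1\le k\le g-2$.

Let $\delta_C\subset C^3$ be the small diagonal, and let π be the projector $\mathrm{diag}-o\times C-C\times o$. The *modified diagonal* of Gross and Schoen [GS] is $\Delta_C=\pi^{\otimes3}_*\delta_C$. All these cycles are homologically trivial.

We say that C has **property (∞)** if $\Delta_C$ and all the Ceresa cycles have infinite order modulo *algebraic* equivalence. For hyperelliptic curves they are all torsion.

### Previous results

Let $F_N$ be the Fermat curve $x^N+y^N=1$.

- Harris [Ha] showed that the Ceresa cycle of $F_4$ is nonzero modulo algebraic equivalence, and Bloch [Bl] showed that it has infinite order. Kimura [Ki] proved infinite order for the Klein quartic. These are the only two Fermat quotients for which [N2] records infinite order as known. One can add the curves that dominate them.
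- Otsubo [Ot] verified numerically that the first Ceresa cycle of $F_N$ is nonzero modulo algebraic equivalence for 4 ≤ N ≤ 1000. He obtained infinite order under an unproved irrationality statement about a value ${}_3F_2(1)$.
- Eskandari and Murty [EM] proved infinite order modulo *rational* equivalence when N has a prime factor greater than 7, and asked about cyclic quotients of prime degree. Nemoto [N2] treated some quotients, also modulo rational equivalence.
- The non-hyperelliptic quotients $y^3=x^4+x$ and $y^3=x^4+1$ have torsion Ceresa cycle modulo algebraic equivalence [BS, LS].
- The recent preprint [Gr] proves that $\Delta_C$ has infinite order modulo algebraic equivalence for the *very general* plane curve of each degree at least 4.

### New results

**Theorem A.** *For every N ≥ 4, the Fermat curve $F_N$ has property (∞).*

By specialization, this also implies the result just quoted on very general plane curves.

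**Theorem B.** *Let C → **P**¹ be an abelian cover of degree d, unramified outside {0, 1, ∞}, with C non-hyperelliptic of genus at least 3. If d > 2000, then C has property (∞). The same holds whenever d > 13p² for some prime p ≥ 5 not dividing d, for example when d > 325 and 5 ∤ d.*

The examples in [BS, LS] show that some exceptions are necessary. We do not determine the finite list of them.

**Theorem C.** *The translates of $\Delta_{F_N}$ under $(\mu_N^2)^3$ generate a subgroup of the Griffiths group of $F_N^3$ of rank $N^4+O_\epsilon(N^{3+\epsilon})$.*

There are at most N⁴ distinct translates, so this rank is asymptotically as large as possible.

The last theorem concerns the values $\mathscr F_{a,b;c}(1)$ of Asakura and Nemoto, recalled in §5.

**Theorem D.** *Let p be an odd prime and let $a,b\in\frac1{p-1}\mathbf Z$ be positive.*

1. *If a + b ≤ 1, then $\mathscr F_{a,b;a+b}(1)=0$.*
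2. *The value $\mathscr F_{a,b;1}(1)$ is a p-adic unit for all but at most $3p^{5/3}$ of the (p−2)(p−3)/2 pairs with a + b < 1.*

Part 1 is [N1, Conjecture 1.2], proved there when a + b = 1. Asakura conjectures non-vanishing for every pair in part 2; we obtain this only with density one as p → ∞.

### Method

The complex Abel–Jacobi map takes values in a torus, so infinite order there is an irrationality problem. The p-adic Abel–Jacobi map takes values in a vector space, so a single non-congruence suffices.

We combine Bloch's Hodge-type argument with Besser's formula for the p-adic map, in the manner of Darmon and Rotger [DR]. We then reduce to a single step of Frobenius and compare two Frobenius lifts, as in Deligne–Illusie [DI]. The result is an arithmetic analogue of the Collino–Pirola formula [CP] for the infinitesimal invariant. For suitable characters it equals the square of a beta value, which is visibly a p-adic unit.

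## 2. A non-vanishing criterion

Put $X=F_N$, $\delta=\delta_X$, $G=\mu_N^2$, $t=x^N$ and $s=1-t=y^N$. We write ≈ for equality in Chow groups with rational coefficients modulo algebraic equivalence.

The characters of G are the pairs $\chi=(\alpha,\beta)\in(\frac1N\mathbf Z/\mathbf Z)^2$. We use representatives in [0,1) and put $z_\chi=x^{N\alpha}y^{N\beta}$. Call χ *nondegenerate* if α, β, α+β ∉ **Z**, and *holomorphic* if α, β > 0 and α+β < 1.

It is classical (see [Ot, §4]) that H¹(X) is the direct sum of lines $H^\chi$, one for each nondegenerate χ. The line $H^\chi$ has type (1,0) exactly when χ is holomorphic, and it is then spanned by
$$\omega_\chi=z_\chi\,\frac{dt}{ts}.$$

Given χ₁ and χ₂, put χ₃ = −χ₁−χ₂. Let $\varepsilon\in\mathbf Q[G^3]$ be the idempotent attached to the orbit
$$\{(h\chi_1,h\chi_2,h\chi_3):h\in(\mathbf Z/N)^\times\}.$$

Let p ≥ 5 be a prime not dividing N. Call (χ₁, χ₂) **p-admissible** if
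$$\chi_1,\quad\chi_2,\quad p\chi_1,\quad p\chi_2,\quad p\chi_3$$
are all holomorphic. For i = 1, 2, put
$$(m_i,n_i)=(\lfloor p\alpha_i\rfloor,\lfloor p\beta_i\rfloor),\qquad w_i(t)=t^{m_i}(1-t)^{n_i},$$
and define
$$T=\int_0^1\!\!\int_0^1\frac{w_1(t)w_2(u)-w_1(u)w_2(t)}{t-u}\,dt\,du .$$
Since $m_i+n_i\le p-1$, the integrand is an integral polynomial of degree at most p−2 in each variable. Hence $T\in\mathbf Z_{(p)}$.

**Theorem 2.1.** *If (χ₁, χ₂) is p-admissible and T ≢ 0 mod p, then εδ has nonzero p-adic Abel–Jacobi class, and εδ ≉ 0.*

The proof is in §3. We apply the theorem through two lemmas.

**Lemma 2.2.** *If $(m_1,n_1)-(m_2,n_2)=(1,-1)$, then T ≢ 0 mod p.*

*Proof.* Write $w_1=tw$ and $w_2=(1-t)w$, where $w=t^m(1-t)^n$ and m+n ≤ p−2. The integrand is w(t)w(u), so
$$T=\left(\frac{m!\,n!}{(m+n+1)!}\right)^2.\qquad\square$$

**Lemma 2.3.** *Let C = X/H have genus at least 3, where H ⊂ G. Suppose χ₁, χ₂, χ₃ are nonzero and trivial on H, and εδ ≉ 0. Then C has property (∞).*

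*Proof.* Up to permutation of the factors, each term of $\Delta_C-\delta_C$ has the form o × Z or C × Z. Its pullback to X³ is invariant, modulo algebraic equivalence, under one factor of G³, so it is killed by ε. The pullback of $\delta_C$ is $\sum_{h,h'\in H}(1,h,h')\delta$. Thus ε sends the pullback of $\Delta_C$ to $|H|^2\varepsilon\delta$, and $\Delta_C\not\approx0$.

Suppose that $W_k\approx(-1)_*W_k$ for some 1 ≤ k ≤ g−2. We use Beauville's decomposition $[C]=\sum_{j\ge0}C_{(j)}$ and the Fourier transform $\mathcal F$ [Be]. Since $k!\,W_k=[C]^{*k}$, the component of index 1 gives
$$C_{(0)}^{*(k-1)}*C_{(1)}\approx0.$$
Applying $\mathcal F$ gives $\Theta^{k-1}\cdot\mathcal FC_{(1)}\approx0$, where Θ is the theta class.

The cycle $\mathcal FC_{(1)}$ belongs to the motive h³(J). By Künnemann [Kü], $\Theta^{g-3}$ induces an isomorphism of Chow motives $h^3(J)\to h^{2g-3}(J)(g-3)$. Its inverse is a correspondence and so preserves algebraic equivalence. Since k−1 ≤ g−3, we get $\mathcal FC_{(1)}\approx0$.

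Now $\mathcal FC_{(1)}=\frac16\mathrm{pr}_{J*}(\ell^3)$, where ℓ is the Poincaré class on C × J. Its pullback under the sum map C³ → J is
$$\pm\tfrac16\,\mathrm{pr}_{123*}(\pi_{01}+\pi_{02}+\pi_{03})^3,$$
where $\pi_{0i}$ is the pullback of π to C × C³ from the factors 0 and i. The projector $\pi^{\otimes3}$ kills every monomial that omits one of the indices 1, 2, 3. What remains is $\pm\mathrm{pr}_{123*}(\pi_{01}\pi_{02}\pi_{03})=\pm\Delta_C$. Hence $\Delta_C\approx0$, a contradiction. □

## 3. Proof of Theorem 2.1

Let $K=\mathbf Q_p(\mu_N)$, with residue field of order $q=p^\nu$. Each χᵢ is nondegenerate, so $\varepsilon H^*(X^3)\subset H^1(X)^{\otimes3}$. In particular εδ is homologically trivial. Its p-adic Abel–Jacobi class is
$$\mathrm{AJ}_p(\varepsilon\delta)\in H^3_{\rm dR}(X_K^3)/\mathrm{Fil}^2=\big(\mathrm{Fil}^2H^3_{\rm dR}(X^3_K)\big)^\vee .$$
The Bloch–Kato exponential sends it to the étale Abel–Jacobi class in $H^1(K,H^3_{\text{ét}}(X^3_{\bar K},\mathbf Q_p(2)))$; see [B2, NN]. The exponential is injective here, because the representation is crystalline of weight −1.

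### Step 1. If εδ ≈ 0, then AJₚ(εδ) = 0

Algebraic equivalence is unchanged by extension of algebraically closed fields. So over some number field we can write $\varepsilon\delta=Z_*D$. Here D is a homologically trivial divisor on a smooth projective curve Y, and Z = εZ is a correspondence with rational coefficients.

The **Q**[G³]-span of the image of
$$Z_*:H^1(Y,\mathbf Q)\to\varepsilon H^3(X^3,\mathbf Q)$$
has only the Hodge types (2,1) and (1,2). The target is an irreducible **Q**[G³]-module, since its characters form one Galois orbit and each occurs once. It contains the type (3,0), since pχ₁, pχ₂, pχ₃ are holomorphic.

Therefore $Z_*=0$ on H¹, in Betti and hence in étale cohomology. By functoriality, the étale Abel–Jacobi class vanishes over a finite extension of K. Restriction is injective with $\mathbf Q_p$-coefficients, so $\mathrm{AJ}_p(\varepsilon\delta)=0$.

**From now on we assume AJₚ(εδ) = 0, and we prove T ≡ 0 mod p.**

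### Step 2. The regulator formula

Let U ⊂ X be the complement of {x = 0}, over $\mathbf Z_p$. Its coordinate ring $R=\mathbf Z_p[1/x,y/x]$ is free over $\mathbf Z_p[1/t]$, with basis $(1/x)^i(y/x)^j$ for 0 ≤ i, j < N. It is graded by the characters of G, and
$$R^\chi=\begin{cases}z_\chi t^{-1}\mathbf Z_p[1/t]&\text{if }\chi\text{ is holomorphic},\\ z_\chi t^{-2}\mathbf Z_p[1/t]&\text{if }-\chi\text{ is holomorphic}.\end{cases}\tag{1}$$
For the weak completion $R^\dagger$, replace $\mathbf Z_p[1/t]$ by its weak completion.

Put
$$L=\frac{1-s^p-t^p}{p}\equiv\sum_{k=1}^{p-1}\frac{t^k}{k}\pmod p .$$
Define a Frobenius lift φ on $R^\dagger$ by
$$\varphi(x)=x^p(1+pLt^{-p})^{1/N},\qquad\varphi(y)=y^p .$$
Then $\varphi(t)=t^p+pL$, and φ sends the χ-part to the pχ-part. The K-linear extension of $\Phi=\varphi^\nu$ commutes with G.

For nondegenerate χ, the χ-part of the Monsky–Washnitzer group H¹(U) is $H^\chi$, because the automorphisms x ↦ ζx fix X∖U pointwise. On this line Φ acts by a Weil number $\lambda_\chi=\lambda_{p\chi}$ of complex absolute value $q^{1/2}$. Write $\lambda_i=\lambda_{\chi_i}$. Then Φ − λ₁λ₂ is invertible on H¹(X).

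Let a = (a₁, a₂) and b = (b₁, b₂) be pairs of 1-forms, with aᵢ and bᵢ cohomologous and in the same nontrivial eigenspace. Let hᵢ be the unique primitive of aᵢ − bᵢ in that eigenspace, and set
$$M(a,b)=[h_1a_2-h_2b_1]\in H^1(U).$$
If also $b_i-c_i=de_i$ and $f_i=h_i+e_i$, direct expansion gives
$$f_1a_2-f_2c_1=(h_1a_2-h_2b_1)+(e_1b_2-e_2c_1)+d(e_1h_2).\tag{2}$$
Hence M(a,c) = M(a,b) + M(b,c).

Let $\omega_i=\omega_{\chi_i}$, ω = (ω₁, ω₂) and λω = (λ₁ω₁, λ₂ω₂). Put
$$\Xi(\omega)=M(\Phi\omega,\lambda\omega)\in H^{-\chi_3}.$$
We claim that for $\eta\in H^{\chi_3}$,
$$\mathrm{AJ}_p(\varepsilon\delta)(\omega_1\otimes\omega_2\otimes\eta)=\pm\big\langle(\Phi-\lambda_1\lambda_2)^{-1}\Xi(\omega),\,\eta\big\rangle .\tag{3}$$

This follows from three properties of Besser's finite polynomial cohomology. See [B1], in particular Theorem 1.2, and [BLZ, §2.4] for the product formula.

1. For Y smooth and proper over $\mathcal O_K$, the group $H^i_{\rm fp}(Y,n)$ is a functorial extension of $\mathrm{Fil}^nH^i_{\rm dR}$ by $H^{i-1}_{\rm dR}/\mathrm{Fil}^n$, compatibly with cup products. For a curve this gives $H^2_{\rm fp}(Y,2)=H^1_{\rm dR}$ and $H^3_{\rm fp}(Y,2)=K$.

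2. Let $\sum n_jZ_j$ be a homologically trivial combination of smooth relative curves in a threefold Y. Its Abel–Jacobi class takes the value $\sum n_j\,\tilde w|_{Z_j}$ on $w\in\mathrm{Fil}^2H^3_{\rm dR}$, for any lift $\tilde w\in H^3_{\rm fp}(Y,2)$.

3. Let $P_i(\Phi)$ kill the class of ωᵢ. On U, a lift of ωᵢ is a pair (ωᵢ, gᵢ) with $dg_i=P_i(\Phi)\omega_i$. Let P be the polynomial whose roots are the products of a root of P₁ and a root of P₂, and write $P(T_1T_2)=Q_1P_1(T_1)+Q_2P_2(T_2)$. The product $\xi\in H^1_{\rm dR}$ of the two lifts satisfies
$$P(\Phi)\xi=\pm\big[Q_1(\Phi,\Phi)(g_1\cdot\omega_2)-Q_2(\Phi,\Phi)(\omega_1\cdot g_2)\big],$$
where the two copies of Φ act on the two factors.

Choose lifts $\tilde\omega_i\in H^1_{\rm fp}(X,1)$ and $\tilde\eta\in H^1_{\rm fp}(X,0)$ in the corresponding eigenspaces of G. Their exterior product is fixed by ε. By properties 1 and 2, the left side of (3) is therefore
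$$\tilde\omega_1\cup\tilde\omega_2\cup\tilde\eta=\pm\langle\xi,\eta\rangle.$$
In property 3 take $P_i=1-T_i/\lambda_i$, $Q_1=T_2/\lambda_2$ and $Q_2=1$. Since $\Phi\omega_i-\lambda_i\omega_i=d(-\lambda_ig_i)$, we obtain $(\Phi-\lambda_1\lambda_2)\xi=\pm\Xi(\omega)$. This proves (3).

The lines $H^{\chi_3}$ and $H^{-\chi_3}$ are dual, so our assumption gives Ξ(ω) = 0.

### Step 3. Reduction to one step of Frobenius

Since pχᵢ is holomorphic and $H^{p\chi_i}$ is a line, we can write
$$p^{-1}\varphi\omega_i=\omega_i'+df_i,\qquad\omega_i'\in\mathbf Q_p\,\omega_{p\chi_i},\qquad f_i\in R^\dagger[1/p]^{\,p\chi_i}.$$
The pair (pχ₁, pχ₂) is holomorphic and has the same idempotent ε. So Step 2 also gives Ξ(ω′) = 0.

Put $M_0=M(\varphi\omega,p\omega')$. Compute M(Φφω, λpω′) by additivity in two ways, through λφω and through Φpω′. This gives
$$\varphi\,\Xi(\omega)+\lambda_1\lambda_2M_0=\Phi M_0+p^2\,\Xi(\omega').$$
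Thus (Φ − λ₁λ₂)M₀ = 0, and so M₀ = 0. In other words,
$$p^{-1}f_1\,\varphi\omega_2-f_2\,\omega_1'=dg\qquad\text{for some }g\in R^\dagger[1/p]^{-p\chi_3}.\tag{4}$$

### Step 4. Expansion at x = 0

Let $\mathcal O$ and $\mathcal O_t$ be the p-adic completions of $\mathbf Z_p((x))$ and $\mathbf Z_p((t))$. Map $R^\dagger$ to $\mathcal O$ using $y=(1-t)^{1/N}$, which is a unit of $\mathbf Z_p[[t]]$.

Call a series *regular* if it has no negative powers. For $r\in\mathcal O_t[1/p]$, write $r=r^-+r^+$ for its polar and regular parts, and Res r for the coefficient of t⁻¹. Then $z_\chi r$ is regular exactly when r is. A series with regular differential is regular.

The ring $\mathcal O$ has a second Frobenius lift ψ, given by $\psi(x)=x^p$, which preserves regularity. We compare φ and ψ by integrating from $\psi(t)=t^p$ to $\varphi(t)=t^p+pL$.

Write $\omega_i=v_i\,dt$ and $z_i=z_{p\chi_i}$, and put
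$$c_{i,k}=\psi\left(\frac1{(k-1)!}\frac{d^{k-1}v_i}{dt^{k-1}}\right).$$
Since $v_i=t^{\alpha_i-1}s^{\beta_i-1}$ has exponents in $\mathbf Z_p$, we have $c_{i,k}\in z_i\mathcal O_t$. Also $c_{i,1}\equiv z_iw_i/(ts)^p$ mod p. Define
$$h_i=\sum_{k\ge1}\frac{p^{k-1}}kL^kc_{i,k},\qquad h_{12}=\sum_{j,k\ge1}\frac{p^{j+k-2}}{j(j+k)}L^{j+k}c_{1,j}c_{2,k}.$$
We have $dc_{i,k}=k\,c_{i,k+1}\,d(t^p)$, and Taylor's formula gives $\varphi(v_i)=\sum_k(pL)^{k-1}c_{i,k}$. Termwise differentiation therefore yields
$$dh_i=p^{-1}(\varphi\omega_i-\psi\omega_i),\qquad dh_{12}=p^{-1}(h_1\,\varphi\omega_2-h_2\,\psi\omega_1).\tag{5}$$

Because p ≥ 5, every numerical coefficient after the first in each series is divisible by p. For h₁₂ this is clear when 3 ≤ j+k < p. For n = j+k ≥ p it follows from $n-2-2\log_pn\ge1$. Writing $h_i=z_ir_i$ with $r_i\in\mathcal O_t$, we obtain
$$r_i\equiv w_ir,\qquad h_{12}\equiv\tfrac12h_1h_2\pmod p,\qquad\text{where } r=\frac{L}{(ts)^p}.\tag{6}$$

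Put $e_i=f_i-h_i$. Its differential $p^{-1}\psi\omega_i-\omega_i'$ is regular, so eᵢ is regular. By (1), $f_i/z_i$ has only negative powers of t. Hence
$$f_i=z_ir_i^-,\qquad e_i=-z_ir_i^+ .$$
In particular eᵢ is p-integral.

Apply the identity (2) to $a=p^{-1}\varphi\omega$, $b=p^{-1}\psi\omega$ and c = ω′. With (4) and (5), it gives
$$d(g-h_{12}-e_1h_2)=p^{-1}e_1\,\psi\omega_2-e_2\,\omega_1'.$$
The right side is regular, so $g-h_{12}-e_1h_2$ is regular.

The characters pχ₁, pχ₂, pχ₃ are holomorphic and sum to zero. The sums of their first and of their second coordinates are positive integers with total less than 3, so both equal 1. Hence $z_1z_2=z_{-p\chi_3}$. By the second case of (1), $\mathrm{Res}\,(g/z_1z_2)=0$. It follows that
$$\mathrm{Res}\,\frac{h_{12}+e_1h_2}{z_1z_2}=0 .$$
Reduce modulo p using (6), and note that $\mathrm{Res}(r_1^+r_2)=\mathrm{Res}(r_1r_2^-)$. We get
$$0\equiv\mathrm{Res}\big(\tfrac12r_1r_2-r_1^+r_2\big)=\tfrac12\,\mathrm{Res}\big(r_1^-r_2-r_1r_2^-\big).\tag{7}$$

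### Step 5. Evaluation of the residue

Work in $\mathbf F_p((t))$. For a polynomial Q, put μ(Q) = Res(rQ). For 0 ≤ k ≤ p−2, the value $\mu(t^k)$ is the coefficient of $t^{p-1-k}$ in L. Thus
$$\mu(t^k)=\frac1{p-1-k}=-\int_0^1t^k\,dt .$$
Since $r^-=\sum_k\mu(t^k)t^{-k-1}$, checking on monomials gives
$$(Qr)^-=Qr^--\mu_u\!\left(\frac{Q(t)-Q(u)}{t-u}\right),$$
where $\mu_u$ is μ applied in the variable u. Therefore
$$r_1^-r_2-r_1r_2^-=-r\cdot\mu_u\!\left(\frac{w_1(t)w_2(u)-w_1(u)w_2(t)}{t-u}\right).$$
The residue of the right side is −T. So (7) gives T ≡ 0 mod p. This proves Theorem 2.1. □

## 4. Proofs of Theorems A, B and C

### Proof of Theorem A

Take χ₁ = (i,j)/N and χ₂ = (j,i)/N as in the table. Then (m₂,n₂) = (n₁,m₁).

| N | p | (i, j) | (m₁, n₁) | pχ₁ | pχ₃ |
|---|---|---|---|---|---|
| 5k+4, k ≥ 0 | 5 | (2k+2, 2k+1) | (2,1) | (2, N−3)/N | (1,1)/N |
| 5k+3, k ≥ 1 | 5 | (k+1, k) | (1,0) | (2, N−3)/N | (1,1)/N |
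| 5k+2, k ≥ 1 | 5 | (2k+1, 2k) | (2,1) | (1, N−4)/N | (3,3)/N |
| 5k+1, k ≥ 2 | 5 | (k+1, k−1) | (1,0) | (4, N−6)/N | (2,2)/N |
| 6 | 7 | (3,2) | (3,2) | (3,2)/6 | (1,1)/6 |
| 5 | 11 | (2,1) | (4,2) | (2,1)/5 | (2,2)/5 |

Each pair is p-admissible. In the first five rows, T is a unit by Lemma 2.2. In the last row the integrand is
$$t^2(1-t)^2u^2(1-u)^2\big(t(1-u)+u(1-t)\big),$$
so T = 2/60², which is a unit at 11. Theorem 2.1 and Lemma 2.3 give property (∞) for every N in the table.

The remaining N are multiples of 5. Let $\rho:F_N\to F_5$ be the natural map, and regard the characters in the last row as characters of $\mu_N^2$. Then
$$\rho^3_*(\varepsilon\delta_{F_N})=\deg\rho\cdot\varepsilon\delta_{F_5}\not\approx0,$$
so Lemma 2.3 applies again. □

### Proof of Theorem B

Suppose first that d > 2000, and let p ≥ 5 be the least prime not dividing d. Then d > 13p². This is clear for p ≤ 11. For p = 13 we have 385 | d, so d ≥ 2310. For p ≥ 17 we have $d\ge\prod_{5\le\ell<p}\ell>13p^2$, the product being over primes, by Bertrand's postulate.

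So it suffices to treat a prime p ≥ 5 with p ∤ d and d > 13p².

Write $C=F_d/H$. Let Γ be the group of characters trivial on H, and let $\Lambda\subset\mathbf R^2$ be its preimage, a lattice of covolume 1/d. We construct a p-admissible pair in Γ to which Lemma 2.2 applies.

**A short relation.** Put γ = −α−β. The relations $r_1\alpha+r_2\beta+r_3\gamma=0$ holding on Γ form a sublattice of index d in $\mathbf Z^3/\mathbf Z(1,1,1)$, dual to Λ. Choose a nonzero relation minimizing the norm $\max r_i-\min r_i$, whose unit ball has area 3.

Permuting α, β, γ permutes the branch points and does not change C. After such a permutation and a possible change of sign, the relation is
$$A\alpha+B\beta=0,\qquad1\le A\le B\le2A.$$
Minkowski's theorem gives 3B² ≤ 4d, so pB/d < 1/3. Multiplication by p is bijective on Γ, so minimality gives p ∤ gcd(A,B).

If (A,B) is (1,1) or (2,2), the subgroup α+β = 0 has index at most 2 in Γ. It defines a cover branched over at most two points, which is rational. If (A,B) = (1,2), then C is the curve $w^d=(1-t)/t^2$, a double cover of the w-line. Our hypothesis excludes all three cases. Hence A ≥ 2, and B > A if A = 2.

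**Choice of integers.** We claim there are integers j, m, n with
$$\frac{pAB}{d}<j\le\frac A2,\qquad j<\frac A2\ \text{ if }A=B,\tag{8}$$
$$m,n\ge1,\qquad m+n\le p,\qquad Am+Bn\equiv j\pmod p.\tag{9}$$

If A ≢ B mod p, then (9) can be solved with n = p−m whenever j ≢ 0. If A ≡ B, then p ∤ A and (9) can be solved whenever j ≢ A. So only one residue class of j must be avoided, namely 0 or A.

For A = 9 and for A ≥ 11, the interval [A/3, A/2) contains two consecutive integers. Both satisfy (8), and one avoids the forbidden class. In the other cases choose j as follows.

| A | 2, 3, 4, 5 | 6 | 7 | 8 | 10 |
|---|---|---|---|---|---|
| j | 1 | 2 | 3 | 2 | 4 |

Here j and A−j are prime to p. Condition (8) holds because $pAB/d<\min(A/3,\,2A^2/65)$. This proves the claim.

**The characters.** The relation (A,B) is primitive in the dual of Λ. So the form Aα+Bβ maps Λ onto **Z**, with kernel generated by (B,−A)/d. By (9), the lattice pΛ meets the line
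$$A\alpha+B\beta=Am+Bn-j$$
in a coset of $\mathbf Z\cdot p(B,-A)/d$. Choose points of this coset
$$P_1=(m+x_1,\ n-y_1),\qquad P_2=(m-x_2,\ n+y_2),$$
with $0<x_1\le pB/d$ and $0<y_2\le pA/d$.

Then $y_1=(j+Ax_1)/B$ and $x_2=(j+By_2)/A$. From (8),
$$0<x_1<\frac jA<x_2<\frac{2j}A\le1,\qquad0<y_2<\frac jB<y_1<\frac{2j}B\le1 .$$
Since 0 ≤ B−A ≤ A, we also have
$$0<y_1-x_1=\frac{j-(B-A)x_1}{B}\le\frac jB,$$
$$0<x_2-y_2=\frac{j+(B-A)y_2}{A}\le\frac{2j}A-\frac jB .$$
These last two upper bounds are strict when A < B. Together with (8), they give
$$(x_2-x_1)+(y_1-y_2)<1.$$

Put $\chi_i=P_i/p\in\Gamma$. The coordinates of Pᵢ are positive with sum less than p, so χ₁ and χ₂ are holomorphic. The inequalities above show that
$$p\chi_1=(x_1,1-y_1),\qquad p\chi_2=(1-x_2,y_2),\qquad p\chi_3=(x_2-x_1,y_1-y_2)$$
are holomorphic too. Finally (m₁,n₁) = (m,n−1) and (m₂,n₂) = (m−1,n). Lemma 2.2, Theorem 2.1 and Lemma 2.3 complete the proof. □

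### Proof of Theorem C

Modulo algebraic equivalence, $\Delta_X$ is invariant under the diagonal copy of G, so the rank is at most N⁴. Each ring $\varepsilon\mathbf Q[G^3]$ is a field whose degree is the size of the corresponding orbit. So the rank is the number of pairs
$$\mathbf x=(\chi_1,\chi_2)\in(\tfrac1N\mathbf Z/\mathbf Z)^4$$
for which $\varepsilon\Delta_X\not\approx0$. Call the other pairs *bad*. As in Lemma 2.3, $\varepsilon\Delta_X\approx\varepsilon\delta$ when all three χᵢ are nonzero.

Let p ≥ 5 be the least prime not dividing N, so p = O(log N). Let Ω be the image in $(\mathbf R/\mathbf Z)^4$ of the cube
$$|p\mathbf x-\mathbf x_0|_\infty<\tfrac1{12},\qquad\mathbf x_0=(\tfrac43,\tfrac13,\tfrac13,\tfrac43).$$
Every pair of characters in Ω is p-admissible, with (m₁,n₁) = (1,0) and (m₂,n₂) = (0,1). By Theorem 2.1, the Galois orbit of a bad pair misses Ω.

Fix a nonzero smooth function f₀ ≥ 0 supported in $|\cdot|_\infty<1/12$. Let f be the periodization of $f_0(p\mathbf x-\mathbf x_0)$. Its Fourier coefficients satisfy $|\hat f(k)|=p^{-4}|\hat f_0(k/p)|$, so
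$$\sum_k|k|_\infty\,|\hat f(k)|\ll p^5\hat f(0).$$

Let c(y) be the average of $e^{2\pi ihy}$ over $h\in(\mathbf Z/N)^\times$. For a bad **x**, the average of f over its orbit is zero. Hence
$$\hat f(0)\le\sum_{k\ne0}|\hat f(k)|\,|c(k\cdot\mathbf x)|.$$

By the evaluation of Ramanujan sums, the sum of |c(y)| over all y of a given exact order is at most 1. For fixed k ≠ 0, the element k·**x** is uniformly distributed on a cyclic group of order $N/\gcd(N,k)\ge N/|k|_\infty$. So the mean of |c(k·**x**)| over all **x** is at most $\tau(N)|k|_\infty/N$, where τ counts divisors.

The proportion of bad pairs is therefore $O(p^5\tau(N)/N)=O_\epsilon(N^{-1+\epsilon})$. □

## 5. Proof of Theorem D

Let $a,b,c\in\frac1{p-1}\mathbf Z$ be positive, with a+b ≤ c ≤ 1. Put
$$C_k=\frac{(a)_k(b)_k}{(c)_k\,k!},\qquad S_r(t)=\sum_{k<p^r}C_kt^k .$$
Let $\tilde\psi_p$ be the continuous extension to $\mathbf Z_p$ of $n\mapsto\sum_{0<k<n,\,p\nmid k}1/k$. Set
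$$D_0=\tilde\psi_p(a)+\tilde\psi_p(b)-\tilde\psi_p(c),\qquad D_k=\frac{C_k-C_{k/p}}k\quad(k\ge1),$$
where $C_{k/p}=0$ if p ∤ k. The value in question, for the Frobenius $t\mapsto t^p$, is
$$\mathscr F_{a,b;c}(1)=\lim_{r\to\infty}S_r(1)^{-1}\sum_{k<p^r}D_k .$$

We use three facts from [N1, Theorems 1.1, 2.1 and 5.1, and the proof of Corollary 3.5]: the $C_k$ lie in $\mathbf Z_p$, each $S_r(1)$ is a unit, and the r-th term is congruent to the limit modulo $p^r$.

Write $H_m$ for the harmonic numbers. The reflection formula [As, Theorem 2.6] gives $\tilde\psi_p(-m)=H_m-H_{\lfloor m/p\rfloor}/p$.

### Part 1

Here c = a+b. We express the value as an integral that depends continuously on $(a,b)\in\mathbf Z_p^2$, and evaluate it at negative integers.

Put $q_{a,b}(k)=1/k$ for $k\in\mathbf Z_p^\times$. For $k\in p\mathbf Z_p$, put
$$q_{a,b}(k)=\frac1k\left(1-\frac{\Gamma_p(a)\Gamma_p(b)\Gamma_p(c+k)\Gamma_p(1+k)}{\Gamma_p(a+k)\Gamma_p(b+k)\Gamma_p(c)\Gamma_p(1)}\right).$$
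Morita's function $\Gamma_p$ is locally analytic, and $\Gamma_p'/\Gamma_p-\tilde\psi_p$ is constant. So q extends continuously to all $(a,b,k)\in\mathbf Z_p^3$, with
$$q_{a,b}(0)=\tilde\psi_p(a)+\tilde\psi_p(b)-\tilde\psi_p(c).$$

Let $\mu_{a,b}$ be the $\mathbf Z_p$-valued measure on $\mathbf Z_p$ determined by
$$\int t^k\,d\mu_{a,b}(k)={}_2F_1(a,b;1;1-t)\in\mathbf Z_p[[t-1]].$$
This series is the unique power series solution at t = 1, with value 1 there, of the hypergeometric equation with parameters (a,b;a+b). The integral
$$I(a,b)=\int q_{a,b}\,d\mu_{a,b}$$
is continuous on $\mathbf Z_p^2$.

For the given rational a and b, separating the factors divisible by p in each Pochhammer symbol gives $D_k=C_k\,q_{a,b}(k)$. The polynomial $S_r$ satisfies the hypergeometric equation up to the term $p^r(p^r+c-1)C_{p^r}t^{p^r-1}$. So every limit point of $S_r/S_r(1)$ in the compact ring $\mathbf Z_p[[t-1]]$ equals the series above.

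The measures $S_r(1)^{-1}\sum_{k<p^r}C_k[k]$, where [k] is the point mass at k, therefore converge weakly to $\mu_{a,b}$. This proves
$$\mathscr F_{a,b;a+b}(1)=I(a,b).$$

The least residues of −a and −b modulo p are (p−1)a and (p−1)b, whose sum is at most p−1. By continuity it suffices to prove I(−m,−n) = 0 for positive integers m, n whose last base-p digits have sum at most p−1. Put m′ = ⌊m/p⌋ and n′ = ⌊n/p⌋, so that ⌊(m+n)/p⌋ = m′+n′.

For the parameters (−m,−n;−m−n), the polynomial $S=\sum_{k\le\min(m,n)}C_kt^k$ solves the hypergeometric equation. Hence S(1) ≠ 0 and $\mu_{-m,-n}=S(1)^{-1}\sum C_k[k]$. Separating multiples of p again gives
$$S(1)\,I(-m,-n)=E(m,n)-p^{-1}E(m',n'),$$
where
$$E(m,n)=H_m+H_n-H_{m+n}+\sum_{k=1}^{\min(m,n)}\frac{(-m)_k(-n)_k}{(-m-n)_k\,k!\,k}.$$
The Pfaff–Saalschütz formula gives
$$\sum_{k=0}^{\min(m,n)}\frac{(-m)_k(-n)_k}{(-m-n)_k\,k!}\,\frac z{z+k}=\prod_{i=1}^m\frac{1+z/(n+i)}{1+z/i}.$$
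Differentiating at z = 0 shows that E(m,n) = 0 for all m, n ≥ 0. Hence I(−m,−n) = 0. □

### Part 2

Write a = m/(p−1) and b = n/(p−1), with m+n ≤ p−2. By the congruence for r = 1, the value $\mathscr F_{a,b;1}(1)$ is a unit unless p divides
$$\ell(m,n)=H_m+H_n+\sum_{k\ge1}\frac1k\binom mk\binom nk .$$
Vandermonde's identity gives
$$\ell(m,n)-\ell(m-1,n)=\frac1m\binom{m+n}m .$$

We now use the gap argument familiar from the study of harmonic numbers modulo p. Fix n. If m and m+h are both zeros of ℓ(·,n) modulo p in the allowed range, then
$$\sum_{i=1}^h\frac{(m+n+1)_i}{(m+1)_i\,(m+i)}\equiv0\pmod p .$$
Multiplying by $(m+1)_h^2$ gives a polynomial in m of degree 2h−1, with leading coefficient h ≢ 0. So each gap h occurs at most 2h−1 times.

Among the gaps between consecutive zeros, at most $p^{2/3}$ therefore have length at most $p^{1/3}$. At most $p^{2/3}$ are longer, since the total length is less than p. Thus there are at most $1+2p^{2/3}\le3p^{2/3}$ zeros for each n. Summing over n proves the bound. □
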